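# The growth of Artin functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how fast the function in Artin's strong approximation theorem can grow. For polynomial equations over $k[[x_1,\dots,x_m]]$, with $k$ perfect, the worst case is exactly the $m$-th level of the Ackermann hierarchy. In two variables, towers of exponentials of every fixed height occur. In three variables, Artin functions need not have an elementary bound. Artin's theorem as a whole has no primitive recursive bound. The best lower bound previously known was quadratic. For binomial equations in two variables in characteristic zero, we also replace Rond's doubly exponential upper bound by a quadratic bound, which is optimal.

## 1. Introduction

Let $k$ be a field. Let $R_m=k[[x_1,\dots,x_m]]$, with maximal ideal $\mathfrak m$, $\mathfrak m$-adic order $\operatorname{ord}$ and fraction field $K_m$. Let $F$ be a finite system of polynomials in $k[x,Y]$, where $Y=(Y_1,\dots,Y_n)$. Artin [1, Theorem 6.1] proved that for every $i\ge1$ there is a $\beta\ge0$ with the following property:

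> if $y\in R_m^n$ and $F(y)\equiv0 \bmod \mathfrak m^{\beta}$, then there is $\bar y\in R_m^n$ with $F(\bar y)=0$ and $\bar y\equiv y \bmod \mathfrak m^i$.

The least such $\beta$ is written $\beta_F(i)$, and $\beta_F$ is the *Artin function* of $F$. Artin's bound is uniform. We write $B_m(s,i)$ for the maximum of $\beta_F(i)$ over all systems with at most $s$ unknowns and total degree at most $s$ in $(x,Y)$.

Artin raised the problem of estimating these functions in 1970 (see the introduction of [8]). The following was known.

* For $m=1$, $\beta_F$ has a linear bound (Greenberg [2]).
* For every $m$ there is a computable bound (Lascar [5]).
* A linear bound was conjectured for all $m$. Rond [6] disproved this: for $m\geq2$ and $\operatorname{char}k\ne2$, the Artin function of $X^2-ZY^2$ grows at least quadratically.
* For $m=2$, Rond proved doubly exponential upper bounds for binomial ideals over algebraically closed fields of characteristic zero [7], and for isolated singularities [8].

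The survey [9] records that no Artin function was known to grow faster than quadratically. I know of no later improvement.

### Results

Write $f^{(r)}$ for the $r$-th iterate of $f$. Define functions on the positive integers by
$$A_1(i)=2i,\qquad A_{m+1}(i)=A_m^{(i)}(1).$$
Thus $A_2(i)=2^i$, and $A_3(i)$ is a tower of $i$ twos. These functions are increasing, and
$$2i\le A_m(i)\le A_{m+1}(i),\qquad A_m^{(r)}(i)\le A_{m+1}(r+i).\tag{1}$$

**Theorem A.** *Let $m\ge1$.*

1. *Let $k$ be any field. For every $r\geq 1$ there is a single polynomial $F\in\mathbb Z[Y]$ whose Artin function over $R_m$ satisfies $\beta_F(i)>A_m^{(r)}(i)$ for all $i\ge2$.*
2. *Let $k$ be perfect. For every finite system $F\subset k[x,Y]$ there is an $r$ such that $\beta_F(i)\le A_m^{(r)}(i)$ for all $i\ge1$.*

So Greenberg's theorem is the first level of a strict hierarchy, and each additional variable raises the level by exactly one. The uniform bound lies one level higher.

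**Corollary B.** *For every $m\geq1$ there is a constant $c$ such that $B_m(cr,1)>A_{m+1}(r)$ for all $r\geq1$ and, if $k$ is perfect, $B_m(s,i)\le A_{m+1}^{(c)}(s+i)$. Over every field, the function $(m,s,i)\mapsto B_m(s,i)$ has no primitive recursive upper bound.*

Exponential growth already occurs for a short equation.

**Theorem C.** *Let $\operatorname{char}k\neq2$. Over $k[[t,z]]$, the equation*
$$X^2-tY^2=z\,(zQ^6-P^6)(P^6-t^6z^5Q^6)$$
*has only the solution $X=Y=P=Q=0$. Its Artin function satisfies $\beta(i)>3(4^i-1)$ for all $i\ge1$.*

The binomial equations studied in [7] behave very differently.

**Theorem D.** *Let $\operatorname{char}k=0$. Let $F\subset k[Y_1,\dots,Y_n]$ be a system of binomials of degree at most $d$, where $d\geq1$. Over $k[[t,z]]$,*
$$\beta_F(i)\le d(d+1)^n\,i(i+1)+1 .$$

The exponent $2$ is optimal, by Rond's example $X^2-ZY^2$.

### Method

The main work is the lower bound. A norm equation can force a fraction to have no pole along $z=0$. This use of anisotropic forms is classical in Diophantine definability and goes back to Julia Robinson. We show that the equation has solutions of small order even for fractions whose poles are extremely close to $z=0$. We use such fractions to interpolate arbitrarily many approximate solutions of a system in $m$ variables, each at its own scale of $z$. In this way one fixed system in $m+1$ variables iterates the given system arbitrarily often.

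The upper bound is a quantitative version of Artin's proof, extending the treatment of $m\le2$ in [7, 8].

## 2. A norm lemma

Fix $m\ge1$ and put
$$R=R_m,\quad K=K_m,\quad t=x_1,\quad z=x_{m+1},\quad R'=R[[z]],\quad K'=K_{m+1}.$$
Let $\ell=2$ if $\operatorname{char}k\ne2$, and $\ell=3$ otherwise. Adjoin $\tau$ with $\tau^\ell=t$, and write $\operatorname{Nm}$ for the norm of this extension. The norm form $\mathcal N(X)=\operatorname{Nm}\big(\sum_{i<\ell}X_i\tau^i\big)$ is
$$X_0^2-tX_1^2\qquad\text{or}\qquad X_0^3+tX_1^3+t^2X_2^3-3tX_0X_1X_2 .$$
Let $\operatorname{ord}_z$ be the $z$-adic valuation of $K'$. Its residue field is $K$.

**Lemma 1.** *If $0\ne X\in K'^{\,\ell}$, then $\mathcal N(X)\neq0$ and $\operatorname{ord}_z\mathcal N(X)\in\ell\mathbb Z$. Consequently, if $f\in K'$ and $1-zf^\ell$ is a value of $\mathcal N$ over $K'$, then $\operatorname{ord}_zf\ge0$.*

*Proof.* By Eisenstein's criterion $[K(\tau):K]=\ell$, so $\mathcal N$ has no nontrivial zero over the residue field $K$. Hence $\operatorname{ord}_z\mathcal N(X)=\ell\min_i\operatorname{ord}_zX_i$. If $\operatorname{ord}_zf<0$, then $\operatorname{ord}_z(1-zf^\ell)=1+\ell\operatorname{ord}_zf\notin\ell\mathbb Z$. ∎

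Let $v$ be the $t$-adic valuation of $K$. For real $\rho\ge0$, let $v_\rho$ be the Gauss valuation of $K(z)$, given on polynomials by
$$v_\rho\Big(\sum a_iz^i\Big)=\min_i\big(v(a_i)+i\rho\big).$$
For a polynomial $g$, the function $\rho\mapsto v_\rho(g)$ is nondecreasing. The valuation of a tuple means the minimum over its entries.

**Lemma 2.** *Let $P=\prod_{j=1}^n(z-t^{e_j})$, where the $e_j$ are positive integers congruent to $1$ modulo $\ell$, not necessarily distinct. Let $g\in R[1/t][z]$ satisfy $v_\rho(g)\ge v_\rho(P)$ for all $\rho\ge0$. Then $g\in R[z]$, and*
$$P^\ell-zg^\ell=\mathcal N(X)\quad\text{for some }X\in R'^{\,\ell}.$$

*Proof.* Taking $\rho=0$ gives $g\in R[z]$. Taking $\rho=1$ gives $g\in(t,z^n)$. So $H=P^\ell-zg^\ell$ satisfies
$$H\equiv z^{\ell n}\pmod{(t,z^{\ell n+1})}.\tag{2}$$

Suppose $e$ occurs $\mu\geq1$ times among the $e_j$. Put $c=v_e(P)$ and
$$p(s)=t^{-c}P\big(t^e(1+s)\big),\qquad \gamma(s)=t^{-c}g\big(t^e(1+s)\big).$$
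Both lie in $R[s]$, and $p$ is $s^\mu$ times a unit of $R[[s]]$. Since $\ell$ is invertible, $(1+s)^{1/\ell}\in R[[s]]$. Since $\tau^e=\tau\, t^{(e-1)/\ell}$, we have
$$t^{-\ell c}H\big(t^e(1+s)\big)=p^\ell-t^e(1+s)\gamma^\ell=\operatorname{Nm}\big(p-\tau^e(1+s)^{1/\ell}\gamma\big).$$

Apply Weierstrass preparation over the complete local ring $R[\tau]$. The argument of the norm is a unit times a distinguished polynomial $w_e\in R[\tau][s]$ of degree $\mu$. Then $\operatorname{Nm}(w_e)\in R[s]$ is distinguished of degree $\ell\mu$. It divides the left side in $R[[s]]$. By uniqueness of Weierstrass division, it also divides it in $R[s]$.

Put $W_e(z)=t^{e\mu}w_e(z/t^e-1)$. This is a monic polynomial in $R[\tau][z]$, congruent to $z^\mu$ modulo $t$, and $\operatorname{Nm}(W_e)$ divides $H$ in $K[z]$.

Extend $v$ to an algebraic closure of $K$. The polynomial $\operatorname{Nm}(w_e)(S-1)\in R[S]$ is monic with unit constant term, so its roots have valuation $0$. Thus all roots of $\operatorname{Nm}(W_e)$ have valuation $e$. In particular, the polynomials $\operatorname{Nm}(W_e)$ for distinct $e$ are pairwise coprime in $K[z]$.

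Let $W=\prod_eW_e$. The monic polynomial $\operatorname{Nm}(W)$ divides $H$ in $K[z]$, hence in $R[z]$. Write $H=u\operatorname{Nm}(W)$. Since $\operatorname{Nm}(W)\equiv z^{\ell n}\bmod t$, congruence (2) gives $u\in1+(t,z)$. Therefore $u=u_1^\ell$ for some $u_1\in R'$, and $H=\operatorname{Nm}(u_1W)$. ∎

## 3. Proof of Theorem C

Here $R=k[[t]]$ and $\ell=2$.

Suppose $(P,Q)\ne(0,0)$. If $\operatorname{ord}_zP\le\operatorname{ord}_zQ$, the right side of the equation has $z$-adic order $1+12\operatorname{ord}_zP$. Otherwise it has order $7+12\operatorname{ord}_zQ$. Both numbers are odd, which Lemma 1 forbids. So every solution has $P=Q=0$, and then $X=Y=0$.

Fix $i\ge1$. Put $e_j=3(2^j-1)$, so that $e_0=0$ and $e_{j+1}=2e_j+3$. Let
$$p=\prod_{j=1}^{i}(z-t^{e_{2j-1}}),\qquad q=\prod_{j=1}^{i-1}(z-t^{e_{2j}}),\qquad b=t^{e_{2i}}.$$
(The fraction $p/q$ is a non-archimedean relative of the rational approximations to $\sqrt z$ of Zolotarev and Newman.)

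The function $\psi(\rho)=v_\rho(p/q)$ vanishes at $0$. It has slope $1$ on $[e_{2j},e_{2j+1}]$ for $0\le j<i$, and slope $0$ elsewhere. By induction on $j\le 2i$, we have $3\psi(e_j)=e_j$ for even $j$ and $3\psi(e_j)=2e_j+3$ for odd $j$. Since $v_\rho(z-b)=\min(\rho,e_{2i})$, it follows that
$$v_\rho(z-b)\le3\psi(\rho)\le2v_\rho(z-b)+3\qquad(\rho\ge0).$$

So Lemma 2 applies to the pairs $\big((z-b)q^3,\;p^3\big)$ and $\big(p^3,\;t^3(z-b)^2q^3\big)$. Multiplying the two norms gives $X,Y\in k[[t,z]]$ with
$$X^2-tY^2=\big((z-b)^2q^6-zp^6\big)\big(p^6-t^6z(z-b)^4q^6\big).$$
Thus $(X,Y,p,q)$ solves the equation modulo $b$. It is not congruent to zero modulo $\mathfrak m^i$, because $\operatorname{ord}q=i-1$. Hence $\beta(i)>e_{2i}=3(4^i-1)$. ∎

## 4. The lower bound

**Definition.** Let $f$ map the positive integers to themselves. Let $F\subset\mathbb Z[x_1,\dots,x_m][T,W]$ be a finite system, where $T$ is one unknown and $W$ is a tuple of unknowns. We say that $F$ *realizes $f$ in dimension $m$* if:

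* every zero of $F$ over the field $K_m$ has $T=0$;
* for every $N\ge1$ there is a tuple $w$ over $R_m$ with $F(t^N,w)\equiv0\bmod t^{f(N)}$.

Such a system also realizes every smaller function.

**Lemma 3.** *In a fixed dimension $m$ the following hold.*

1. *The function $N\mapsto cN$ is realized for every integer $c\ge1$.*
2. *If $f$ and $g$ are realized, so is $g\circ f$.*
3. *If $f$ is realized, there is a system $G\subset\mathbb Z[x][Y]$ of degree at most $2$ in $Y$ with the following properties. It has no zero over $K_m$, and for every $N\geq1$ some tuple $y$ with entries in $t^{-N}R_m$ has all $G_a(y)\in t^{f(N)}R_m$.*

*Proof.* For the first assertion, take the equation $T^c=0$.

For the second, let $F$ and $F'$ realize $f$ and $g$. Take the system
$$F_a(T,W)=T'U_a\ \ (\text{all }a),\qquad F'(T',W')=0.$$
A zero has $T'=0$, hence $F(T,W)=0$, hence $T=0$. For the approximate solution take $T=t^N$ and $T'=t^{f(N)}$, with the corresponding tuples $w,w'$, and $U_a=F_a(t^N,w)/t^{f(N)}$.

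For the third, introduce new unknowns for the monomials in $(T,W)$ up to the degree of $F$, and define them successively by quadratic equations. This makes $F$ linear. Then add the equation $ST=1$. In the approximate solution, $S=t^{-N}$ and all other entries lie in $R_m$. ∎

The next proposition is the central step.

**Proposition 4.** *Suppose $f$ is realized in dimension $m$ and $f(N)\ge4N$ for all $N$. Then $n\mapsto f^{(n)}(1)$ is realized in dimension $m+1$.*

*Proof.* We use the notation of Section 2. By Lemma 3, the function $25f$ is realized. Let $G=(G_a)$ be the corresponding quadratic system from Lemma 3(3).

**Step 1: a system without solutions.** Take two copies $Y^0,Y^1$ of the unknowns of $G$. Take further unknowns $U_{ab}$, and $\ell$-tuples of unknowns $X_i^\epsilon$ and $X_{ab}$. Let $\Sigma$ consist of the following equations, for $\epsilon\in\{0,1\}$ and all indices $i,a,b$:
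$$1-z\big(z(Y_i^\epsilon)^2\big)^\ell=\mathcal N(X_i^\epsilon),\tag{3}$$
$$1-zU_{ab}^\ell=\mathcal N(X_{ab}),\tag{4}$$
$$t^{100}\big(G_a(Y^0)\,G_b(Y^1)\big)^4=zU_{ab}.\tag{5}$$

Suppose $\Sigma$ has a solution over $K'$. By Lemma 1, all $z(Y_i^\epsilon)^2$ and all $U_{ab}$ have $\operatorname{ord}_z\ge0$. Hence so do all $Y_i^\epsilon$. Reducing (5) modulo $z$ gives $G_a(\bar Y^0)G_b(\bar Y^1)=0$ in $K$ for all $a,b$. So $\bar Y^0$ or $\bar Y^1$ is a zero of $G$, which is impossible. Thus $\Sigma$ has no solution over $K'$.

**Step 2: interpolation.** Put $N_1=1$, $N_{j+1}=f(N_j)$ and $e_j=24N_j+1$. Then
$$e_1=25,\qquad e_j\equiv1\bmod\ell,\qquad e_{j+1}\ge3e_j.$$
By the choice of $G$, there are tuples $y_j$ over $R[1/t]$ with
$$v(y_j)\ge-e_j/24,\qquad v(G(y_j))\ge e_{j+1}\qquad(j\geq 1).$$
Put $y_{-1}=y_0=0$ and $\theta_j=t^{e_j}/(t^{e_j}-z)$. Then $v(y_j-y_{j-2})\ge-e_j/24$, and
$$v_\rho(\theta_j)=\max(0,e_j-\rho),\qquad v_\rho(\theta_j-1)=\max(0,\rho-e_j).$$

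Fix $n\ge1$. Define
$$Y^\epsilon=\sum_{\substack{1\le l\le n\\ l\equiv\epsilon\ (2)}}(y_l-y_{l-2})\,\theta_l,\qquad P=\prod_{l=1}^n(z-t^{e_l})^8,\qquad M=2e_{n+1}.$$
As $\rho$ grows, $Y^0$ and $Y^1$ take turns moving to the next approximate solution. We show that one of them is always close enough to an approximate solution.

Since $-e_l/24+\max(0,e_l-\rho)\ge-\rho/24$, and $G$ is quadratic,
$$v_\rho(Y^\epsilon)\ge-\rho/24,\qquad v_\rho(G(Y^\epsilon))\ge-\rho/12\qquad(\rho\ge0).\tag{6}$$

Now let $1\le j\le n$ and $2e_j\le\rho\le2e_{j+1}$, and take $\epsilon\equiv j\bmod 2$. Summing over $1\leq l\le n$ with $l\equiv j\bmod2$, we have
$$Y^\epsilon-y_j=\sum_{l\le j}(y_l-y_{l-2})(\theta_l-1)+\sum_{l\ge j+2}(y_l-y_{l-2})\,\theta_l .$$
In the first sum $e_l\le\rho/2$, so each term has
$$v_\rho\ge\rho-\tfrac{25}{24}e_l\ge\tfrac{23}{48}\rho.$$
In the second sum $e_l\ge3e_{j+1}\ge3\rho/2$, so each term has
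$$v_\rho\ge\tfrac{23}{24}e_l-\rho\ge\tfrac{21}{48}\rho.$$
Both $Y^\epsilon$ and $y_j$ have $v_\rho\ge-\rho/24$, and $G$ is quadratic. Therefore $v_\rho\big(G(Y^\epsilon)-G(y_j)\big)\ge\frac{19}{48}\rho$. Also $v(G(y_j))\ge e_{j+1}\ge\rho/2$. Hence
$$v_\rho(G(Y^\epsilon))\ge\tfrac{19}{48}\rho.\tag{7}$$

Let $H_{ab}\in K(z)$ be the left side of (5), evaluated at our $Y^0,Y^1$. For $50\le\rho\le M$, estimates (6) and (7) give $v_\rho(H_{ab})\ge4\big(\frac{19}{48}-\frac1{12}\big)\rho\ge\rho$. For $\rho\le50$, estimate (6) gives $v_\rho(H_{ab})\ge100-\frac23\rho\ge\rho$. Thus
$$v_\rho(H_{ab})\ge\rho\qquad(0\le\rho\le M).\tag{8}$$

**Step 3: an approximate solution of $\Sigma$.** We have $PH_{ab}\in R[1/t][z]$, and $P(0)$ is a power of $t$. Also $v_\rho(P)=v(P(0))$ for $\rho\ge M$. So the value $h_{ab}=H_{ab}(0)$ lies in $R[1/t]$, and
$$v(h_{ab})\ge v_M(PH_{ab})-v_M(P)\ge M.$$
That is, $h_{ab}\in t^MR$.

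Put $U_{ab}=(H_{ab}-h_{ab})/z$. Then $PU_{ab}\in R[1/t][z]$. By (8), $v_\rho(U_{ab})\ge0$ for $\rho\le M$. This remains true for $\rho\ge M$, because there $v_\rho(PU_{ab})$ is nondecreasing and $v_\rho(P)$ is constant.

Likewise $Pz(Y_i^\epsilon)^2\in R[1/t][z]$, and (6) gives $v_\rho\big(z(Y_i^\epsilon)^2\big)\ge0$ for all $\rho\geq0$.

Apply Lemma 2 with $g=PU_{ab}$ and with $g=Pz(Y_i^\epsilon)^2$, and divide by $P^\ell$. This solves (3) and (4) exactly, with the $U$'s and $X$'s in $P^{-1}R'$. The $Y_i^\epsilon$ also lie in $P^{-1}R'$, by (6) at $\rho=0$. Equation (5) holds with error $h_{ab}$. We have therefore found a tuple $\xi$ such that
$$P\xi\text{ has entries in }R',\qquad\Sigma(\xi)\text{ has entries in }t^MR'.$$

**Step 4: removing the denominator.** Let $d$ be the degree of $\Sigma$ in its unknowns, and put $\Phi(D,V)=D^d\,\Sigma(V/D)$. Let $\Phi'$ be obtained from $\Phi$ by the automorphism $\sigma:z\mapsto z+t$ of $R'$. Consider the system
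$$\Phi(D,V)=0,\qquad\Phi'(D',V')=0,\qquad T^{16}=DS+D'S'.\tag{9}$$
It does not depend on $n$. By Step 1, every solution over $K'$ has $D=D'=0$, and hence $T=0$.

The tuples $(D,V)=(P,P\xi)$ and $(D',V')=\sigma(P,P\xi)$ solve the first two groups of equations modulo $t^M$.

For the last equation, write $P=t^{8n}p(z/t)$. Here $p\in k[t][s]$ is monic of degree $8n$, and $p\equiv s^{8n}\bmod t$. The resultant of $p(s)$ and $p(s+1)$ is thus a unit of $k[[t]]$. So
$$\alpha(s)p(s)+\alpha'(s)p(s+1)=1$$
for some $\alpha,\alpha'\in k[[t]][s]$ of degree less than $8n$. Consequently
$$t^{16n}=P\cdot t^{8n}\alpha(z/t)+\sigma(P)\cdot t^{8n}\alpha'(z/t),$$
and both cofactors lie in $R'$.

So (9) has a solution over $R'$ modulo $t^M$ with $T=t^n$. Finally, $M\ge N_{n+1}=f^{(n)}(1)$. ∎

**Proof of Theorem A(1).** The function $A_1$ is realized in dimension $1$. Suppose $A_m$ is realized in dimension $m$. Then so is $f=A_m^{(2)}$, and $f(N)\ge4N$. Since $f^{(n)}(1)\ge A_{m+1}(n)$, Proposition 4 shows that $A_{m+1}$ is realized in dimension $m+1$.

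By induction and Lemma 3, the function $N\mapsto A_m^{(r)}(2N)$ is realized in dimension $m$, for all $m$ and $r$. Since $t$ is not a square in $K_m$, two equations $F_1,F_2$ can be replaced by $F_1^2-tF_2^2$. So the function is realized by a single polynomial $F(x,T,W)$ with integer coefficients.

Replace $x$ by a tuple $Z$ of new unknowns. Let $i\ge2$ and $N=i-1$. The tuple $(x,t^N,w)$ solves $F(Z,T,W)=0$ modulo the power of $\mathfrak m$ with exponent $A_m^{(r)}(2N)$.

Suppose an exact solution $(\bar Z,\bar T,\bar W)$ agrees with this tuple modulo $\mathfrak m^i$. Then $x\mapsto\bar Z$ defines an automorphism of $R_m$. Applying its inverse gives a zero of $F(x,T,W)$, so $\bar T=0$. This contradicts $\bar T\equiv t^{i-1}\bmod\mathfrak m^i$. Hence
$$\beta_F(i)>A_m^{(r)}(2i-2)\ge A_m^{(r)}(i).\qquad∎$$

## 5. The upper bound

In this section $k$ is perfect. The degree of a prime ideal of a polynomial ring over $k$ means the sum of the degrees of the components of its zero set over $\bar k$.

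We use four standard facts. In the first three, the polynomial ring has $\nu$ variables, and $I$ is an ideal generated in degree at most $d$, where $d\ge3$.

* **(F1)** The degrees of the minimal primes of $I$ sum to at most $d^\nu$ (Bézout's inequality [3]).
* **(F2)** A prime $\mathfrak p$ is the radical of the ideal generated by its elements of degree at most $\deg\mathfrak p$. If $X'$ is a subset of the variables and $\mathfrak p\cap k[X']=(g)\ne0$, then $\deg g\le\deg\mathfrak p$. (See [3]. The statements over $\bar k$ descend because $k$ is perfect.)
* **(F3)** If $h\in\sqrt I$, then $h^{d^\nu}\in I$ (Kollár [4]).
* **(F4)** Let $g=(g_1,\dots,g_q)\subset R_m[Y]$, and let $\delta$ be a $q\times q$ minor of $\partial g/\partial Y$. If $g(y)\equiv0\bmod\delta(y)^2\mathfrak m^j$ with $j\ge1$, then $g$ has a zero congruent to $y$ modulo $\mathfrak m^j$ (Tougeron; see [1, Lemma 5.11]).

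Theorem A(2) is contained in the next proposition.

**Proposition 5.** *For every $m\ge1$ there is a constant $c$ such that, for all $s,i\ge1$,*
$$B_m(s,i)\le A_m^{(E)}(i)\quad\text{with }E=A_2^{(c)}(s).$$

By (1), this implies
$$B_m(s,i)\le A_{m+1}^{(c')}(s+i)\tag{10}$$
for a constant $c'$ depending on $m$. Inequality (10) also holds for $m=0$, since $B_0\le1$. We argue by induction. Fix $m\ge1$ and assume (10) for $m-1$.

**Lemma 6.** *There is a constant $c_1=c_1(m)$ with the following property. Let $g=(g_1,\dots,g_q)\subset k[x,Y]$, and let $\delta$ be a $q\times q$ minor of $\partial g/\partial Y$. Let $L$ bound the number of unknowns and the degrees of $g$ and $\delta^2$. If*
$$\operatorname{ord}\delta(y)<j,\qquad g(y)\equiv0\bmod\mathfrak m^N,\qquad N\ge A_m^{(c_1)}(L+j),$$
*then $g$ has a zero congruent to $y$ modulo $\mathfrak m^j$.*

*Proof.* Take $c_1\ge2$, so that $N\ge3j$. If $m=1$ or $\delta(y)$ is a unit, (F4) applies directly. Otherwise put $z=x_m$, $\Delta=\delta^2$ and $\bar r=(2j)^{2^{m-1}}$.

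We first make $\Delta(y)$ regular in $z$. Take any series of order less than $J$. Give $x_1$ weight $w\ge1$ and the other variables weight $1$. The exponents of $x_1$ in the monomials of least weight are less than $J$, and they decrease weakly as $w$ grows. So for some integer $w\in[1,J]$, only one exponent occurs. For this $w$, the substitution $x_1=z^w$ causes no cancellation among those monomials, and gives a series of order less than $J^2$.

Repeating this gives an automorphism $x_a\mapsto x_a+z^{w_a}$ $(a<m)$, with all $w_a\le\bar r$, after which $\Delta(y)$ is $z$-regular of some order $r\le\bar r$. Apply it to the equations and to $y$. The degrees are now at most $L\bar r$.

Write $\Delta(y)=uW$, with $u$ a unit and $W$ distinguished of degree $r$. Write $y=WQ+\eta$, where the entries of $\eta$ are polynomials in $z$ of degree less than $r$.

Regard the non-leading coefficients of $W$ and the coefficients of $\eta$ as unknowns. Let $\mathcal S$ be the system over $k[x_1,\dots,x_{m-1}]$ saying that $g(\eta)$ and $\Delta(\eta)$ have zero remainder modulo $W$. Reduction modulo the generic monic polynomial $W$ does not increase total degree. So the degree of $\mathcal S$ and its number of unknowns are at most $2L\bar r^2$.

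Let $\mathfrak n$ be the maximal ideal of $R_{m-1}$. The ring $R_m/(W)$ is free over $R_{m-1}$ with basis $1,\dots,z^{r-1}$, and $\mathfrak m^r\subset\mathfrak nR_m+(W)$. Hence the actual coefficients solve $\mathcal S$ modulo $\mathfrak n^{\lfloor N/r\rfloor}$.

Since $m\ge2$, we have $A_m(i)\ge2^i$. By (10) for $m-1$, a large enough $c_1$ therefore ensures
$$N\ge\bar r\,B_{m-1}(2L\bar r^2,3j).$$
So $\mathcal S$ has an exact solution $(W',\eta')$ congruent to $(W,\eta)$ modulo $\mathfrak n^{3j}$.

Put $y'=W'Q+\eta'$. Then $y'\equiv y\bmod\mathfrak n^{3j}R_m$, and $W'$ divides $g(y')$ and $\Delta(y')$. Both $W'$ and $\Delta(y')$ are $z$-regular of order $r$, so they are associates. Since $\operatorname{ord}\Delta(y')<2j$ and $g(y')\equiv0\bmod\mathfrak m^{3j}$, we get $g(y')\equiv0\bmod\Delta(y')\mathfrak m^j$. Apply (F4). ∎

**Proof of Proposition 5.** Fix the number $n\ge1$ of unknowns and put $\nu=m+n$. For $d\ge3$, let $b_e(d,i)$ be the least integer $\ge i$ that bounds $\beta_I(i)$ for all ideals $I$ generated in degree at most $d$ with $\dim k[x,Y]/I\le e$. Giving the zero ring dimension $-1$, we have $b_{-1}(d,i)=i$.

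For $e\ge0$, put
$$D=d^\nu,\qquad L=d^{2\nu^2},\qquad j=b_{e-1}(L,i),\qquad N=L\cdot A_m^{(c_1)}(L+j).$$
Note that $N>D(j+1)$. We claim that
$$b_e(d,i)\le D^2N.\tag{11}$$

Let $I$ be as above, and suppose $I(y)\subset\mathfrak m^{D^2N}$. Then some minimal prime $\mathfrak p$ of $I$ satisfies $\mathfrak p(y)\subset\mathfrak m^N$. Otherwise, choose in each minimal prime an element whose value at $y$ has order less than $N$. By (F1) and (F3), the $D$-th power of their product lies in $I$, and its value has order less than $D^2N$, a contradiction.

It suffices to find a zero of $\mathfrak p$ congruent to $y$ modulo $\mathfrak m^i$. We may assume $\mathfrak p\ne0$.

Suppose some $h\notin\mathfrak p$ of degree at most $L$ has $\operatorname{ord}h(y)\ge j$. By (F2), $h$ and the elements of $\mathfrak p$ of degree at most $D$ generate an ideal of dimension at most $e-1$, whose zeros in $R_m^n$ are zeros of $\mathfrak p$. The definition of $j$ then gives the required zero. So we may assume
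$$\operatorname{ord}h(y)<j\quad\text{for all }h\notin\mathfrak p\text{ with }\deg h\le L.\tag{12}$$

The $x_a$ are algebraically independent modulo $\mathfrak p$. Otherwise (F2), applied to a minimal dependent subset, gives a nonzero element of $\mathfrak p\cap k[x]$ of order at most $D<N$.

Choose a transcendence basis $\mathcal T$ of the function field of $\mathfrak p$ consisting of all the $x_a$ and some of the $Y_b$. Choose it so that the inseparable degree of this field over $k(\mathcal T)$ is minimal. Let $Y_1,\dots,Y_q$ be the remaining unknowns, and let $g_a$ generate $\mathfrak p\cap k[\mathcal T,Y_a]$. By (F2), $\deg g_a\le D$.

We check that $\partial g_a/\partial Y_a\ne0$. If it vanishes, $k$ has positive characteristic $p\le D$. Moreover $\partial g_a/\partial Y_b=0$ for every $Y_b\in\mathcal T$, since otherwise exchanging $Y_b$ and $Y_a$ would lower the inseparable degree. As $k$ is perfect, we can write
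$$g_a=\sum_{\gamma\in\{0,\dots,p-1\}^m}x^\gamma h_\gamma^p,\qquad h_\gamma\in k[\mathcal T,Y_a].$$
Take $h_\gamma\ne0$. It has smaller degree than $g_a$, so $h_\gamma\notin\mathfrak p$. The series $x^\gamma h_\gamma(y)^p$ have pairwise disjoint supports, so $\operatorname{ord}h_\gamma(y)\ge(N-D)/D\ge j$. This contradicts (12).

Thus $\delta=\prod_a\partial g_a/\partial Y_a$ is a Jacobian minor of $g$ that does not lie in $\mathfrak p$. The algebra $k(\mathcal T)[Y_1,\dots,Y_q]/(g)$ is finite over $k(\mathcal T)$, so $\mathfrak p$ is a minimal prime of $(g)$. By (F1) and (F2), some $h\notin\mathfrak p$ of degree at most $D^\nu$ lies in all the other minimal primes of $(g)$.

Both $h\delta$ and $\delta^2$ have degree at most $L$. By (12), $\operatorname{ord}(h\delta)(y)<j$. Lemma 6 gives $\bar y\equiv y\bmod\mathfrak m^j$ with $g(\bar y)=0$, and necessarily $h(\bar y)\ne0$. The kernel of evaluation at $\bar y$ is a prime containing $(g)$ but not $h$, so it contains $\mathfrak p$. Since $j\ge i$, this proves (11).

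Now take $n=s$ and $d=\max(s,3)$, and apply (11) $\nu+1$ times. All values of $D$ and $L$ that occur are at most $\Lambda=d^{(2\nu^2)^{\nu+1}}$. Each application replaces a bound $j$ by at most
$$\Lambda^3A_m^{(c_1)}(\Lambda+j)\le A_m^{(c_1+4\Lambda)}(j).$$
So $B_m(s,i)\le A_m^{(E)}(i)$ with $E=(\nu+1)(c_1+4\Lambda)$. For fixed $m$, this $E$ is bounded by a fixed iterate of $A_2$ evaluated at $s$. ∎

**Proof of Corollary B.** The upper bound is (10).

For the lower bound, fix a system realizing $A_m$ in dimension $m$. Chain $r$ copies of it as in Lemma 3(2), and add the equation $T=t$. The resulting system has bounded degree and $O(r)$ unknowns. It has no exact solution, but it has a solution modulo $t^{A_{m+1}(r)}$, because $A_m^{(r)}(1)=A_{m+1}(r)$.

Finally, it is classical that every primitive recursive function of positive integers is bounded by some $A_m^{(r)}$ applied to the sum of its arguments. A primitive recursive bound for $B$ would thus give $m$ and $r$ with $B_m(s,i)\le A_m^{(r)}(m+s+i)$ for all $s,i$. By Theorem A(1), there is an $s$ such that
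$$B_m(s,i)>A_m^{(r+1)}(i)\ge A_m^{(r)}(2i)\qquad(i\ge2).$$
These inequalities contradict each other for $i\ge m+s$. ∎

## 6. Proof of Theorem D

Let $F(y)\equiv0$ modulo the power of $\mathfrak m$ in the statement.

**Separating the orders.** Among the $n+1$ disjoint intervals $[(d+1)^li,(d+1)^{l+1}i)$, $0\le l\le n$, one contains none of the numbers $\operatorname{ord}y_j$. Call it $[T,(d+1)T)$. Put $D=dT$ and $M=D(i+1)+1$. Then $F(y)\equiv0\bmod\mathfrak m^M$.

Call $y_j$ *small* if $\operatorname{ord}y_j<T$, and *large* otherwise. A monomial of degree at most $d$ in small entries has order at most $D$. A monomial involving a large entry has order greater than $D$. So in each binomial, either every nonzero term involves a large entry, or there are two nonzero terms and both involve only small entries.

Replace the large entries by $0$. This does not change $y$ modulo $\mathfrak m^i$, and it solves the binomials of the first kind. It remains to treat the small entries and the binomials of the second kind.

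**Preparation.** As in [7], make a linear change of coordinates and write $y_j=u_jP_j$. Here $u_j$ is a unit, and $P_j\in k[[t]][z]$ is distinguished of degree $\operatorname{ord}y_j$.

A binomial $aY^\alpha-a'Y^{\alpha'}$ gives a congruence $UP\equiv U'P'\bmod\mathfrak m^M$, where $U=a\prod u_j^{\alpha_j}$, $P=\prod P_j^{\alpha_j}$, and $U',P'$ are defined likewise. The polynomials $P$ and $P'$ have the same order $e\le D$, which is also their degree. We have
$$(1-U/U')P+(P'-P)\in\mathfrak m^M.$$
The initial form of $P$ has $z$-degree $e$, while $\deg_z(P'-P)<e$. So the initial forms of the two summands cannot cancel, and both summands lie in $\mathfrak m^M$. Therefore
$$U/U'\equiv1\bmod\mathfrak m^{Di+1},\qquad P\equiv P'\bmod t^{Di+1}.\tag{13}$$

**The units.** Write $u_j=c_j\exp(\eta_j)$ with $c_j\in k^*$ and $\eta_j\in\mathfrak m$. By (13), $ac^\alpha=a'c^{\alpha'}$ and $(\alpha-\alpha')\cdot\eta\in\mathfrak m^i$. Let $\bar\eta_j$ be the part of $\eta_j$ of degree less than $i$. The units $\bar u_j=c_j\exp(\bar\eta_j)$ satisfy all the remaining binomials exactly, and $\bar u_j\equiv u_j\bmod\mathfrak m^i$.

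**The polynomials.** Consider all roots of all the $P_j$ in an algebraic closure of $k((t))$. Call two roots $\zeta,\zeta'$ equivalent if $v(\zeta-\zeta')\ge i$.

For such a root $\zeta$, the least valuation of a coefficient of the polynomial $P(\zeta+t^is)$ is
$$\sum_{P(\zeta')=0}\min\big(i,v(\zeta-\zeta')\big)\le Di,$$
where roots are counted with multiplicity. After division by an element of this valuation, the reduction of $P(\zeta+t^is)$ has degree equal to the number of roots of $P$ equivalent to $\zeta$. By (13), $P'$ gives the same reduction. So $P$ and $P'$ have equally many roots in each class.

Replace every root of every $P_j$ by the arithmetic mean of its class, and call the resulting monic polynomials $\bar P_j$. Since $\operatorname{char}k=0$, each root moves by an element of valuation at least $i$. The construction commutes with the Galois action. Hence $\bar P_j\in k[[t]][z]$ and $\bar P_j\equiv P_j\bmod t^i$. The equality of the root counts gives
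$$\prod_j\bar P_j^{\alpha_j}=\prod_j\bar P_j^{\alpha'_j}$$
for every remaining binomial.

Thus $\bar y_j=\bar u_j\bar P_j$ for small entries, and $\bar y_j=0$ for large entries, is an exact solution congruent to $y$ modulo $\mathfrak m^i$. ∎
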